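# A Kronecker limit formula for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a limit formula for the Laplacian of an arbitrary Ricci-flat K3 surface. It relates the regularized determinant to the genus two theta lift of the Siegel modular form $\chi_{12}/\chi_{10}^2$. For Enriques surfaces, it complements the expression of the analytic torsion by the Borcherds $\Phi$-function.

## 1. Introduction

Kronecker's limit formula expresses the determinant of the Laplacian of a flat elliptic curve by the Dedekind $\eta$-function. For Enriques surfaces, the role of $\eta$ is played by the Borcherds $\Phi$-function [5]. Its Petersson norm computes the analytic torsion [23], and Kawaguchi, Mukai and Yoshikawa [13] showed that even $j(\tau)-j(\tau')$ can be recovered from it.

The torsion is the quotient of two determinants, taken on the even and the odd functions of the covering K3 surface. Their product, the determinant of the K3 surface itself, is invisible to holomorphic torsion. Following work of Jorgenson and Todorov, Borcherds [6, Sect. 15] conjectured that it is given by the theta lift of $E_4/\eta^{24}$. A formula of this type was announced in [22], and equivariant analogues of the conjecture were proved in [24], [18]. Here we prove a limit formula on the whole $57$-dimensional moduli space. Its automorphic side turns out to have genus two.

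Let $X$ be a K3 surface with a Ricci-flat metric of volume one. Let $\Delta=d^*d$ be the Laplacian on functions, $G$ its Green operator, and $\zeta(s)$ its spectral zeta function. We have
$$\log\det\Delta=-\zeta'(0),\qquad \zeta(s)=\frac1{16\pi^2(s-2)}+\zeta^*(2)+O(s-2).$$
Let $W$ be the curvature operator on anti-self-dual $2$-forms and $e=|W|^2/8\pi^2$ the Euler density. Choose an $L^2$-orthonormal basis $\alpha_1,\dots,\alpha_{19}$ of anti-self-dual harmonic forms, with pointwise inner products $\varphi_{ab}=\langle\alpha_a,\alpha_b\rangle$. Using $L^2$-norms, set
$$T=\sum_{a,b}\|G\varphi_{ab}\|^2-\Big\|\sum_aG\varphi_{aa}\Big\|^2,\qquad \mathcal E(X)=336\,\zeta^*(2)+7\,\|Ge\|^2+8\,T .$$

The period of $X$ is a positive $3$-plane $P$ in $\mathbb L\otimes\mathbf R$, where $\mathbb L$ is the K3 lattice. Let $\Theta_P$ be the genus two Siegel theta function of $(\mathbb L,P)$, of weight $8$. Write $Z=\binom{\tau_1\ z}{z\ \tau_2}\in\mathfrak H_2$, $Y=\operatorname{Im}Z$ and $q_j=e^{2\pi i\tau_j}$. We normalize Igusa's cusp forms by
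$$\chi_{10}=(2\cos2\pi z-2)q_1q_2+\cdots,\qquad \chi_{12}=(2\cos2\pi z+10)q_1q_2+\cdots,$$
and define
$$\Psi(P)=\int^{\rm reg}_{\mathrm{Sp}_4(\mathbf Z)\backslash\mathfrak H_2}\frac{\chi_{12}}{\chi_{10}^2}\,\Theta_P\,\frac{dZ}{(\det Y)^3}.$$
Here $dZ$ is Lebesgue measure. The regularization is explained in Sect. 5.2.

**Theorem 1.1.** *There is a constant $C$ such that, for every Ricci-flat K3 surface $X$ of volume one with period $P$,*
$$105\,\zeta'(0)+\pi^2\mathcal E(X)=\frac{\Psi(P)}{16\pi}+C .$$

**Corollary 1.2.** *There is a constant $C'$ such that, for every Ricci-flat Kähler Enriques surface $S$ whose universal covering $X$ has volume one,*
$$\log\det\Delta_S=\frac18\log\|\Phi(S)\|-\frac{\Psi(P)}{3360\pi}+\frac{\pi^2}{210}\,\mathcal E(X)+C' .$$

The formula does not make the determinant alone a theta lift, and we do not compute $C$. The presence of $\zeta^*(2)$ can be expected from flat $4$-tori. There $\zeta'(0)$ and $\zeta^*(2)$ are the Kronecker constants of two dual lattices, and the genus two lift of $1$ gives their sum (cf. [19]).

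One ingredient of the proof is a curvature formula for the determinant itself. An anti-self-dual harmonic form $\alpha$ of norm one determines a hyperbolic $3$-space through $P$ in the period domain. Let $D_\alpha$ be its Laplace–Beltrami operator.

**Theorem 1.3.** *We have*
$$D_\alpha\log\det\Delta=\frac1{960\pi^2}\int_X\big(|W|^2|\alpha|^2+2|W\alpha|^2\big)-\frac{19}{15}.$$

We prove Theorem 1.1 by applying $D_\alpha$ to both sides. On the left, everything cancels except a constant and a quadratic expression in one tensor of Green pairings. On the right, the residue along $\chi_{10}=0$ is the same quadratic expression in a genus one theta lift. We identify first the two tensors, and then the two sides, by the maximum principle on compact hyperbolic $3$-manifolds in the moduli space. Thus no analysis of collapsing metrics is needed.

Several ideas come from earlier work. The quaternionic decomposition of $1$-forms in Sect. 2.3 underlies the instanton propagators of [8]; see [11], [15] for determinants on hyperkähler manifolds. The term $\|Ge\|^2$ was suggested by the fourth order field which cancels the twistor anomaly in [9], [4]. Poisson equations with quadratic sources were found for lifts of $1/\chi_{10}$ by Bossard, Cosnier-Horeau and Pioline [7]. The auxiliary Lemma 7.1 is what string duality suggests for the heterotic $F^4$ coupling (cf. [14]). Identifying an invariant with a theta lift through its differential equation and singularities is the method of [23] and [21].

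Sect. 2 contains preliminaries. In Sects. 3 and 4, we vary the Green potentials and the zeta function, and prove Theorem 1.3. Sect. 5 treats the theta lifts, and Sect. 6 the discriminant locus. In Sect. 7, we prove Theorem 1.1 and list some open problems.

## 2. Ricci-flat K3 surfaces and their periods

### 2.1. The period domain

Let $\mathcal G$ be the space of positive $3$-planes in $\mathbb L\otimes\mathbf R$. For $P\in\mathcal G$, write $\lambda=\lambda_++\lambda_-\in P\oplus P^\perp$. We denote the intersection number by $\lambda^2$. We write $\lambda\cdot\lambda'$ and $|\lambda|$ for the Euclidean structure obtained by changing the sign on $P^\perp$.

A root $\delta\in\mathbb L$, $\delta^2=-2$, defines $\mathcal H_\delta=\{P\mid P\perp\delta\}$, of codimension $3$. Let $\mathcal G^\circ$ be the complement of the discriminant locus $\bigcup\mathcal H_\delta$. The Ricci-flat metrics of volume one are parametrized by $O(\mathbb L)\backslash\mathcal G^\circ$ and depend smoothly on $P$ [3, Ch. 12]. A point of the discriminant locus is *generic* if it is orthogonal to only one pair of roots $\pm\delta$. Near such a point we set $r=|\delta_+|$.

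Let $\alpha\in P^\perp$ be a unit vector and $U=P\oplus\mathbf R\alpha$. The positive $3$-planes in $U$ form a hyperbolic $3$-space $\mathbb H_U$. Along $\mathbb H_U$, we let $\alpha$ be the unit normal to $P$ in $U$. If $\omega_1,\omega_2,\omega_3$ is an orthonormal basis of $P$, three orthogonal geodesics of $\mathbb H_U$ are given by
$$\omega_i\mapsto\omega_i\cosh t+\alpha\sinh t,\qquad \omega_j\mapsto\omega_j\quad(j\ne i).\tag{2.1}$$
Let $\partial_i$ denote differentiation at $t=0$ along the $i$-th geodesic. Then $D=D_\alpha=\sum_i\partial_i^2$.

### 2.2. A uniqueness principle

**Lemma 2.1.** *Let $h(P,\alpha)$, $P\in\mathcal G^\circ$, be smooth, $O(\mathbb L)$-invariant and even in $\alpha$. Assume that $h=o(1/r)$ at every generic point of the discriminant locus. Assume also that $(D-k)h=c$ on every $\mathbb H_U\cap\mathcal G^\circ$, for fixed constants $k\ge0$ and $c$.*

1. *If $k>0$ and $c=0$, then $h=0$.*
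2. *If $k=0$ and $h$ is independent of $\alpha$, then $c=0$ and $h$ is constant.*

*Proof.* Suppose that $\mathbb H_U$ meets $\mathcal G^\circ$. It then meets the discriminant locus in a discrete set. At a generic point of this set, $r$ is comparable to the distance, so the singularity of $h|_{\mathbb H_U}$ is removable.

Around any other point of the set, take a small ball $B\subset\mathbb H_U$. By Baire's theorem, there are $g_n\to1$ in $O(3,19)$ such that non-proportional roots have linearly independent projections to $g_nU$. Then $g_nB$ meets the discriminant locus only at generic points. The maximum principle bounds $h$ on $g_nB$ uniformly in $n$. So $h$ is bounded on the punctured ball $B$, and this singularity is removable too.

If $U$ is rational and anisotropic, its stabilizer in $O(\mathbb L)$ acts cocompactly on $\mathbb H_U$. Hence $h|_{\mathbb H_U}=0$ in case (1). In case (2), $c=0$ and $h|_{\mathbb H_U}$ is constant. Such $U$ are dense by weak approximation on the Grassmannian, because the anisotropic $4$-dimensional subspaces of $\mathbb L\otimes\mathbf Q_p$ form a non-empty open set. By continuity, the conclusions hold for all $U$. Finally, the $\mathbb H_U$ through a point span its tangent space, and $\mathcal G^\circ$ is connected. ∎

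### 2.3. Hyperkähler identities

Let $\mu$ be the volume form and $(\ ,\ )$ the $L^2$-product. Choose parallel self-dual forms with $\omega_i\wedge\omega_j=\delta_{ij}\mu$. A $2$-form $\xi$ defines a skew endomorphism $\hat\xi\theta=\sqrt2*(\theta\wedge\xi)$ of $T^*X$. The $I_i=\hat\omega_i$ satisfy the quaternion relations. For anti-self-dual $\xi,\xi'$, the $I_i$ commute with $\hat\xi$, and $\hat\xi\hat\xi'+\hat\xi'\hat\xi=-2\langle\xi,\xi'\rangle$. If $\xi$ is closed, then
$$\sqrt2\,d\theta\wedge\xi=(d^*\hat\xi\theta)\mu,\qquad\text{so}\qquad d^*\hat\xi d=0.\tag{2.2}$$

From now on $\alpha=\alpha_1$, $A=\hat\alpha$ and $\varphi=\varphi_{11}$. Thus $A^2=-\varphi$, and the Weitzenböck formula reads $\nabla^*\nabla\alpha=2W\alpha$. Set
$$H_if=-\sqrt2\,dI_idf,\qquad B_i=-d^*AI_id .$$
Then $H_i=-2\sqrt{-2}\,\partial\bar\partial$ for the complex structure with Kähler form $\sqrt2\omega_i$, and we also apply $H_i$ to $(1,1)$-forms. By (2.2), the self-dual part of $H_if$ is $(\Delta f)\omega_i$, and $H_if\wedge\alpha=(B_if)\mu$.

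For a symmetric tensor $S$ and an orthonormal coframe $e^k$, put $S_i=\sqrt2\sum S_{kl}\,e^k\wedge I_ie^l$. Then $H_if=-(\nabla^2f)_i$, and
$$\sum_iS_i\wedge S'_i=4\big(\operatorname{tr}S\operatorname{tr}S'-\langle S,S'\rangle\big)\mu.\tag{2.3}$$
By $SO(4)$-invariance, it suffices to check this for $S=S'=\operatorname{diag}(1,1,1,1)$ and $\operatorname{diag}(1,1,-1,-1)$. The values are $48\mu$ and $-16\mu$.

**Lemma 2.2.** *Let $\xi$ be anti-self-dual and $\theta(\xi)=\sqrt2*d\xi$. Let $f_i$ be the functions of mean zero with $(\Delta f_i)\mu=-H_i\xi$. Then*
$$\sum_iB_if_i=d^*A\theta(\xi),\qquad \sum_i\|f_i\|^2=\|\xi\|^2-\sum_c(\xi,\alpha_c)^2 .$$

*Proof.* By (2.2), the images of $d,I_1d,I_2d,I_3d$ are mutually orthogonal. A $1$-form orthogonal to all of them is coclosed with anti-self-dual differential, hence harmonic, hence zero. Therefore
$$1=dGd^*-\sum_iI_idGd^*I_i .$$
Integration by parts gives $\Delta f_i=d^*I_i\theta(\xi)$. Since $\theta(\xi)$ is coclosed, we get $\sum I_idf_i=-\theta(\xi)$, which gives the first formula.

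The last relation also says that $\sum f_i\omega_i+\xi$ is closed. Its cohomology class is $\sum(\xi,\alpha_c)\alpha_c$. Integrating its square gives the second formula. ∎

## 3. Variation of the Green potentials

### 3.1. Set up

We put
$$\rho=\sum_a\varphi_{aa},\quad u_{ab}=G\varphi_{ab},\quad u_a=u_{1a},\quad u=u_{11},\quad v=G\rho,\quad w=Ge .$$
We introduce the symmetric tensor
$$F_{abcd}=(\varphi_{ab},u_{cd})+(\varphi_{ac},u_{bd})+(\varphi_{ad},u_{bc})$$
and the numbers
$$Q_1(F)=\sum_{a,b,c}F_{1abc}^2,\qquad Q_2(F)=\sum_c\Big(\sum_aF_{1caa}\Big)^2,$$
$$\mathcal R=\sum_a\|u_a\|^2-(u,v),\qquad \mathcal I=\int_X\big(|W|^2\varphi+2|W\alpha|^2\big).$$
We lift the geodesics (2.1) to families of hyperkähler triples on $X$. Then $\partial_i$ and $D$ also apply to functions and forms on $X$. Write $Lf=(\Delta f)\mu$.

**Lemma 3.1.** *The families can be chosen so that $\partial_i\omega_j=\delta_{ij}\alpha$ and $D\omega_j=\omega_j$. Then*
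$$\partial_i\mu=0,\quad D\mu=2(1-\varphi)\mu,\quad (\partial_iL)f=(B_if)\mu,\quad (DL)f=\big(d^*(1+2\varphi)df\big)\mu .$$
*Moreover, $\partial_i(e\mu)$ and $D(e\mu)$ can be computed from the Pontryagin forms $-p_1/2$ of the Kähler metrics $\sqrt2(\omega_i+t\alpha)$.*

*Proof.* In the $i$-th family, keep $\omega_j$ fixed for $j\ne i$, and solve
$$(\omega_i\cosh t+\alpha\sinh t+H_i\psi_t)^2=\mu .$$
This gives $\psi_t=t^2u/2+O(t^3)$, so $D\omega_j=\omega_j+H_ju$. Now $H_ju=\mathcal L_V\omega_j$ for a multiple $V$ of $\nabla u$ which does not depend on $j$. Pulling back each family by $\exp(-t^2V/6)$ removes this term.

By the chain rule, $\partial_i$ and $D$ of a local expression in the triple depend only on $\partial_i\omega_j$ and $D\omega_j$. We may therefore use the non-closed orthogonal triples obtained by replacing $\omega_i$ with $(1+t^2\varphi)^{1/2}\omega_i+t\alpha$, and then multiplying all three forms by $\kappa=1+t^2(1-\varphi)/6$. Their volume form is $\kappa^2\mu$, and
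$$Lf=\Big(d^*\kappa\big((1+t^2\varphi)^{1/2}-tAI_i\big)df\Big)\mu .$$
This gives the four formulas. To second order, these metrics are conformal to the stated Kähler metrics. The form $p_1$ is conformally invariant, and $e\mu=-p_1/2$ for hyperkähler metrics. ∎

Suppose that $f$ has mean zero and solves $Lf=\sigma$ along the families. Suppose also that $\partial_i\sigma=-H_i\xi$ for one anti-self-dual form $\xi$. Then $(\Delta\partial_if)\mu=-H_i(f\alpha+\xi)$, so Lemma 2.2 applies to $f\alpha+\xi$ with $f_i=\partial_if$. Since $\theta(f\alpha)=A\,df$, applying $D$ to $Lf=\sigma$ gives
$$\Delta Df=D\sigma/\mu-\Delta f-2d^*A\theta(\xi).\tag{3.1}$$

### 3.2. Harmonic forms

We move the classes $\alpha_a$ by parallel transport along (2.1).

**Proposition 3.2.** *We have $DF_{1111}=15F_{1111}$ and $DT=84\mathcal R-2Q_1(F)+2Q_2(F)$.*

*Proof. Step 1.* Let $\beta$ be anti-self-dual and harmonic. Put $k=(\alpha,\beta)$ and $g=G\langle\alpha,\beta\rangle$. The transported class is $\beta+k\big((\cosh t-1)\alpha+\omega_i\sinh t\big)$. A closed form is determined by its class and its self-dual part. So differentiating $\beta\wedge\omega_j=0$ and using (2.2) gives
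$$\partial_i\beta=k\omega_i+H_ig,\qquad D\beta=3k\alpha+2\sqrt2\,d(A\,dg).$$
Let $\sigma=-\beta\wedge\beta-\|\beta\|^2\mu$. Then $\partial_i\sigma=-H_i(2g\beta)$. By (2.3) and Bochner's formula,
$$\sum_iH_ig\wedge H_ig=\big(4d^*(\Delta g\,dg)+2\Delta|dg|^2\big)\mu .$$
Since $\Delta g=\langle\alpha,\beta\rangle-k$, we obtain
$$D\sigma/\mu=\Delta\big(2kg+2\|\beta\|^2u-4|dg|^2\big)-4d^*\hat\beta A\,dg-8d^*\big(\langle\alpha,\beta\rangle dg\big).\tag{3.2}$$
The last two terms cancel against $-2d^*A\theta(2g\beta)=-4d^*A\hat\beta\,dg$ in (3.1). After polarization,
$$Du_{ab}=-4\langle du_a,du_b\rangle-u_{ab}+\delta_{1a}u_b+\delta_{1b}u_a+2\delta_{ab}u+\text{const}.\tag{3.3}$$

*Step 2.* Take $\beta=\alpha$. Put $E=\int u\sigma=F_{1111}/3$ and $E'=\int\varphi|du|^2$. By (3.3), Lemma 2.2 and (3.2), respectively,
$$\int(Du)\sigma=7E-4E',\qquad 2\sum_i\int\partial_iu\,\partial_i\sigma=12E',\qquad\int u\,D\sigma=8E-8E' .$$
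The sum is $15E$.

*Step 3.* In this step, repeated indices are summed. Put $U_{ab}=u_{ab}-\delta_{ab}v$, so that $T=\int U_{ab}u_{ab}\,\mu$. Put also $J=\int U_{ab}\langle du_a,du_b\rangle$ and $J'=\int\varphi\,U_{ab}u_{ab}$. Since $U_{aa}=-18v$, formula (3.3) gives
$$(U_{ab},Du_{ab})=-4J-T+2\mathcal R-36(u,v).$$
Lemma 2.2 applies to $\partial_iu_{ab}$ with $\xi_{ab}=u_{ab}\alpha+u_a\alpha_b+u_b\alpha_a$. We have $(\xi_{ab},\alpha_c)=F_{1abc}$ and
$$\langle\xi_{ab},\xi_{ab}\rangle-\langle\xi_{aa},\xi_{bb}\rangle=\varphi\,U_{ab}u_{ab}+4U_{ab}u_a\varphi_{1b}-2u_au_b(\varphi_{ab}-\delta_{ab}\rho).$$
Insert $\varphi_{1b}=\Delta u_b+\delta_{1b}$ and $\varphi_{ab}-\delta_{ab}\rho=\Delta U_{ab}-18\delta_{ab}$, and integrate by parts. This gives
$$(\partial_iU_{ab},\partial_iu_{ab})=J'+4J+4\mathcal R+36(u_a,u_a)-Q_1+Q_2 .$$
Now $DT$ is twice the sum of these two expressions, plus the contribution $2T-2J'$ of $D\mu$. ∎

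### 3.3. The Euler density

At a given point, choose an orthonormal basis $\varepsilon_b$ of $\Lambda^-$ with $W\varepsilon_b=w_b\varepsilon_b$, such that $E_b=\hat\varepsilon_b$ satisfy $E_1E_2=E_3$. Then $\sum w_b=0$, and the curvature of $T^*X$ is
$$R_{kl}=-\tfrac12\sum_bw_b\langle E_be^k,e^l\rangle E_b.\tag{3.4}$$
It acts on $2$-forms by commutators.

**Proposition 3.3.** *We have*
$$D\|w\|^2=\frac{\mathcal I}{64\pi^4}-\frac3{\pi^2}+96(u,w)-2\sum_c\Big(w\alpha+\frac{W\alpha}{8\pi^2},\alpha_c\Big)^2 .$$

*Proof. Step 1.* For a Kähler metric, $-p_1/2=\operatorname{tr}(R^2)/8\pi^2$, where $R$ is the Chern curvature of $T^{1,0}X$. The Hermitian metric of $\omega_i+t\alpha$ differs from the initial one by $1+th$, where
$$h^2=\varphi,\qquad\operatorname{tr}(\sqrt{-1}\,hR)=\sqrt2\,W\alpha .$$
Put $h_t=(1+th)^{-1}h$. The Bott–Chern formulas (see [10, Sect. 1.2]) are $\dot R=\bar\partial\partial h_t$, with covariant derivatives, and $\frac d{dt}\operatorname{tr}R^2=2\bar\partial\partial\operatorname{tr}(h_tR)$. Since $\operatorname{tr}R=0$ at $t=0$, they give
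$$\partial_i(e\mu)=-\frac{H_i(W\alpha)}{8\pi^2},\qquad D(e\mu)=-\frac1{16\pi^2}\sum_iH_i\big\langle\alpha,-\sqrt2\,d_\nabla I_i\nabla\alpha\big\rangle .$$
Here $\alpha$ is regarded as a section of the bundle $\Lambda^-$.

Let $S_{kl}=\langle\nabla_k\alpha,\nabla_l\alpha\rangle$. The $(1,1)$-form in brackets equals $S_i+\frac12H_i\varphi$, and $H_iH_i\varphi=0$. Pairing with a test function and using (2.3), we find
$$D(e\mu)/\mu=-\frac1{4\pi^2}\big(\Delta\operatorname{tr}S-d^*\operatorname{div}S\big).$$

*Step 2.* We claim that $\operatorname{div}S=\frac12d\operatorname{tr}S+A\theta(W\alpha)$. Commuting derivatives gives
$$\big(\operatorname{div}S-\tfrac12d\operatorname{tr}S\big)_l=-2\langle W\alpha,\nabla_l\alpha\rangle+\sum_k\langle\nabla_k\alpha,R_{kl}\alpha\rangle.\tag{3.5}$$
Write $\nabla\alpha=\sum\theta_b\otimes\varepsilon_b$. Closedness of $\alpha$ gives $\sum E_b\theta_b=0$, that is, $\theta_1=E_3\theta_2-E_2\theta_3$. The Bianchi identity gives $\theta(W\alpha)=\sum w_bE_b\theta_b$.

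Both (3.5) and $A\theta(W\alpha)$ are linear in the value of $\alpha$ at the point, so we may take this value to be $\varepsilon_1$. By (3.4), they are then
$$-2w_1\theta_1-w_3E_3\theta_2+w_2E_2\theta_3\qquad\text{and}\qquad-w_1\theta_1+w_2E_3\theta_2-w_3E_2\theta_3 .$$
These agree because $\sum w_b=0$.

*Step 3.* Apply (3.1) with $\sigma=(e-24)\mu$ and $\xi=W\alpha/8\pi^2$. By Steps 1 and 2,
$$Dw=-|\nabla\alpha|^2/8\pi^2-w+48u+\text{const}.$$
Insert this and Lemma 2.2 into
$$D\|w\|^2=2(w,Dw)+2\sum_i\|\partial_iw\|^2+2\int(1-\varphi)w^2 .$$
Apart from the last two terms of the assertion, what remains is
$$\frac1{8\pi^2}\big(w,\,4\langle W\alpha,\alpha\rangle-2|\nabla\alpha|^2\big)+\frac{2\|W\alpha\|^2}{64\pi^4}.$$
The first pairing equals $(w,\Delta\varphi)=(e,\varphi)-24$. ∎

## 4. Variation of the zeta function

### 4.1. The local zeta function

Let $\psi_j$ be real orthonormal eigenfunctions of $\Delta$ with eigenvalues $\lambda_j>0$. Put $\zeta_s=\sum\lambda_j^{-s}\psi_j^2$. This function on $X$ is meromorphic in $s$. By the heat expansion, its residue at $s=2$ is $1/16\pi^2$, it is regular at $s=1$, and $\zeta_0=e/90-1$.

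**Lemma 4.1.** *We have $\Delta\zeta_1=e/12-2$ and $(\Delta\zeta_s)|_{s=2}=w-v$.*

*Proof.* The forms $\lambda_j^{-1/2}d\psi_j$ and $\lambda_j^{-1/2}I_id\psi_j$ are an orthonormal eigenbasis of $1$-forms. The anti-self-dual parts of $\lambda_j^{-1}H_i\psi_j$, together with the $\alpha_a$, are an orthonormal eigenbasis for $\Lambda^-$. We have
$$|d\psi_j|^2=(\lambda_j-\tfrac12\Delta)\psi_j^2,\qquad|\nabla^2\psi_j|^2=(\lambda_j-\tfrac12\Delta)^2\psi_j^2 .$$
By (2.3), the local zeta functions of the two bundles are therefore
$$4\zeta_s-2\Delta\zeta_{s+1},\qquad 3\zeta_s-4\Delta\zeta_{s+1}+\Delta^2\zeta_{s+2}.$$
By the heat expansion, their values at $s=0$ have the form $ce$ and $c'e-\rho$. The constants are determined by integration, since $\int e=24$ and $\int\rho=19$. We get $2\Delta\zeta_1=e/6-4$ and $(\Delta^2\zeta_s)|_{s=2}=e-\rho-5$. ∎

### 4.2. Two sum rules

Put $b_{jk}=\sum_i(B_i\psi_j,\psi_k)^2$. For a function $K(x)$ and $\operatorname{Re}s\gg0$, define
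$$[K]_s=\sum_{j,k}b_{jk}(\lambda_j\lambda_k)^{-1-s/2}K\big(\tfrac12\log(\lambda_k/\lambda_j)\big).$$
Lemma 2.2 for $\xi=\psi_j\alpha$ says that
$$\sum_k\frac{b_{jk}}{\lambda_k}=\int\varphi|d\psi_j|^2,\qquad\sum_k\frac{b_{jk}}{\lambda_k^2}=\int\varphi\psi_j^2-\sum_c(\varphi_{1c},\psi_j)^2 .$$
Let $N(s)=\sum_c(\varphi_{1c},G^s\varphi_{1c})$, an entire function. Since $b_{jk}=b_{kj}$, we obtain
$$[\cosh sx]_s=\big(\varphi,\zeta_s-\tfrac12\Delta\zeta_{s+1}\big),\qquad[\cosh(s-2)x]_s=(\varphi,\zeta_s)-N(s).\tag{4.1}$$

**Lemma 4.2.** *Let $m\in\{1,2\}$. Let $K_s(x)$ be entire in $s$. Assume that, locally uniformly in $s$, it has at most exponential growth in $x$ and equals $\kappa(s)x^{2m}+O(x^{2m+1})$ at $0$. Then $[K_s]_s$ extends to $\operatorname{Re}s>\frac32-m$ with at most a simple pole at $s=2-m$. The residue is $\kappa(2-m)r_m$, where*
$$r_1=\frac{(W\alpha,\alpha)}{32\pi^2},\qquad r_2=\frac1{64\pi^2}\int\big(|W|^2\varphi+|W\alpha|^2\big).$$

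*Proof.* We have
$$\sum_kb_{jk}(\lambda_k-\lambda_j)^{2n}=\sum_i\|(\operatorname{ad}\Delta)^n(B_i)\psi_j\|^2=(P_n\psi_j,\psi_j),$$
where $P_n$ is a differential operator of order $2n+4$ with principal symbol $4^n|\nabla^n_{\theta,\dots,\theta}\alpha|^2|\theta|^4$. With $y=\lambda_k/\lambda_j-1$, it follows that $\sum_kb_{jk}y^{2n}=O(\lambda_j^{2-n})$ for every $n$. So the terms with $|y|\ge\frac12$ contribute an entire function.

Each other term equals $b_{jk}\lambda_j^{-s-2}\big(\kappa(s)(y/2)^{2m}+O(|y|^{2m+1})\big)$. By the Cauchy–Schwarz inequality and Weyl's law, the errors are summable for $\operatorname{Re}s>\frac32-m$. The main term is $\kappa(s)4^{-m}\operatorname{Tr}(P_mG^{s+2+2m})$. Its first residue is given by the principal symbol:
$$r_m=\frac1{16\pi^2}\int_X\operatorname{mean}_{|\theta|=1}|\nabla^m_{\theta,\dots,\theta}\alpha|^2 .$$
For $m=1$, the integral is $\frac14\|\nabla\alpha\|^2=\frac12(W\alpha,\alpha)$. For $m=2$, it is
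$$\tfrac1{24}\Big(\|\nabla^*\nabla\alpha\|^2+\sum(\nabla_k\nabla_l\alpha,\nabla_l\nabla_k\alpha)+\|\nabla^2\alpha\|^2\Big).$$
The first term in parentheses is $4\|W\alpha\|^2$. Since the curvature is divergence free and Ricci flat, each further term exceeds the preceding one by $\frac12\sum\|R_{kl}\alpha\|^2$. By (3.4), this equals $2\int(|W|^2\varphi-|W\alpha|^2)$. ∎

### 4.3. The values at $s=0,1,2$

**Proposition 4.3.** *The following hold.*

1. $D\zeta'(0)=\frac{19}{15}-\mathcal I/960\pi^2$.
2. $D\zeta^*(2)=1/8\pi^2-2(u,w)-2\mathcal R$.
3. $(w\alpha_a+W\alpha_a/8\pi^2,\alpha_b)=\sum_cF_{abcc}$.

*Proof.* Conjugate the varying Laplacian by the square root of the volume density, so that it acts on a fixed Hilbert space. By Lemma 3.1, its first derivatives are the $B_i$, and
$$\big((D\Delta)\psi_j,\psi_j\big)=-\lambda_j+\big(\varphi,(4\lambda_j-\Delta)\psi_j^2\big).$$
The $B_i$ are symmetric and annihilate constants. So for $\operatorname{Re}s\gg0$, second order perturbation theory gives
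$$\frac{D\zeta(s)}s=\zeta(s)-(\varphi,4\zeta_s-\Delta\zeta_{s+1})+\sum_{j,k}b_{jk}\frac{\lambda_k^{-s-1}-\lambda_j^{-s-1}}{\lambda_j-\lambda_k}.$$
The last sum is $[\sinh((s+1)x)/\sinh x]_s$. Put $q=s(s+1)/6$ and $p=s+1-q$, and write
$$\frac{\sinh(s+1)x}{\sinh x}=p\cosh sx+q\cosh(s-2)x+sK_s(x).$$
Taylor expansion shows that $K_s$ is entire in $s$ and is $O(x^4)$. Moreover, $K_2=0$ and
$$K_0=x\coth x-\tfrac56-\tfrac16\cosh2x=-\tfrac2{15}x^4+\cdots .$$
By (4.1),
$$\frac{D\zeta(s)}s=\zeta(s)+(s-3)(\varphi,\zeta_s)+\Big(1-\frac p2\Big)(\varphi,\Delta\zeta_{s+1})-qN(s)+s[K_s]_s .$$
At $s=0$, Lemmas 4.1 and 4.2 give the value $\frac{19}{15}+\frac1{120}(e,\varphi)-\frac2{15}r_2$. This is (1).

As $s\to2$, we have $\zeta(s)-(\varphi,\zeta_s)=-(u,\Delta\zeta_s)\to(u,v-w)$ and $(s-2)(\varphi,\zeta_s)\to1/16\pi^2$. Since $p=2$, $q=1$ and $N(2)=\sum\|u_a\|^2$ there, we get (2).

Finally, subtract the two formulas (4.1), and apply Lemma 4.2 to $(\cosh sx-\cosh(s-2)x)/(s-1)=2x^2+\cdots$. At $s=1$, this gives $N(1)-\frac12(\varphi,w-v)=2r_1$, which is (3) for $a=b=1$. The general case follows by polarization. ∎

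Part (1) is Theorem 1.3. By part (3), the last sum in Proposition 3.3 is $Q_2(F)$. When we combine Propositions 3.2, 3.3 and 4.3, the terms $\mathcal I$, $(u,w)$ and $\mathcal R$ all cancel, and we obtain
$$D\big(105\,\zeta'(0)+\pi^2\mathcal E\big)=154-2\pi^2\big(8Q_1(F)-Q_2(F)\big).\tag{4.2}$$

## 5. The theta lifts

In this section, $i=\sqrt{-1}$.

### 5.1. Genus one

Let $y=\operatorname{Im}\tau$ and $s=1/4\pi y$. Let $h_{a_1\cdots a_n}(\lambda)$ be the Hermite polynomial of variance $s$ on $P^\perp$ with leading term $\prod(\lambda\cdot\alpha_{a_k})$. Put
$$E_\lambda=e^{\pi i(\tau|\lambda_-|^2-\bar\tau|\lambda_+|^2)}=q^{-\lambda^2/2}e^{-2\pi y|\lambda_+|^2},\qquad\Theta_{a_1\cdots a_n}=y^{3/2}\sum_{\lambda\in\mathbb L}h_{a_1\cdots a_n}(\lambda)E_\lambda .$$
This series has weight $8+n$ [6, Th. 4.1]. With $d\tau$ denoting Lebesgue measure, define
$$\tilde F_{abcd}=\frac1{8\pi}\int_{\mathrm{SL}_2(\mathbf Z)\backslash\mathfrak H}\frac{\Theta_{abcd}}{\eta^{24}}\,\frac{d\tau}{y^2},$$
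integrating over $\operatorname{Re}\tau$ first. For $y>1$, only vectors with $\lambda^2\ge-2$ survive this integration. So the integral converges and is smooth on $\mathcal G^\circ$.

**Lemma 5.1.** *We have $D\tilde F_{1111}=15\tilde F_{1111}$. At a generic point of $\mathcal H_\delta$,*
$$\tilde F_{1111}=\frac{(\delta\cdot\alpha)^4}{4\sqrt2\,\pi r}+O(1).$$

*Proof.* The singular part is $\frac2{8\pi}(\delta\cdot\alpha)^4\int_1^\infty y^{-1/2}e^{-2\pi yr^2}dy$, which gives the second assertion.

Put $x=\lambda\cdot\alpha$. Along $\mathbb H_U$, the number $N=x^2-|\lambda_+|^2$ is constant, and $D$ acts on functions of $x$ as $(x^2-N)\partial_x^2+3x\partial_x$. Let $g_n=h_{1\cdots1}e^{-(x^2-N)/2s}$, with $n$ indices. From $\partial_xg_n=-g_{n+1}/s$ and $xg_n=g_{n+1}+nsg_{n-1}$, we get
$$(D-15)g_4=s^{-2}\big(g_8+(10s-N)g_6\big)=-8\pi y^{1/2}\partial_y(y^{3/2}g_6).$$
Thus $D-15$ turns the integrand into a multiple of $\partial_{\bar\tau}(\Theta_{111111}/\eta^{24})$. The function in parentheses has weight $2$, and its constant Fourier coefficient tends to $0$ as $y\to\infty$. Stokes' theorem gives the first assertion. ∎

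### 5.2. Genus two: regularization

Put $f=\chi_{12}/\chi_{10}^2$, $y_j=\operatorname{Im}\tau_j$, and
$$\Theta_P=(\det Y)^{3/2}\sum_{\lambda_1,\lambda_2\in\mathbb L}E_{\lambda_1\lambda_2},\qquad E_{\lambda_1\lambda_2}=\exp\Big(\pi i\sum_{j,k}\big(Z_{jk}\,\lambda_{j-}\!\cdot\lambda_{k-}-\bar Z_{jk}\,\lambda_{j+}\!\cdot\lambda_{k+}\big)\Big).$$
The form $f$ has weight $-8$. It has poles of order $4$ along the translates of $\{z=0\}$, which are mutually disjoint. We take principal values along this divisor.

Let $\nu_1$ be a smooth positive $\mathrm{SL}_2(\mathbf Z)$-invariant function equal to $\operatorname{Im}\tau$ for $\operatorname{Im}\tau\ge2$. Let $\nu$ be a smooth positive $\mathrm{Sp}_4(\mathbf Z)$-invariant function equal to $\nu_1(\tau_1)\det Y/y_1$ near the cusps of Siegel's fundamental domain. Let $\kappa$ be a smooth cutoff function on $\mathbf R$ equal to $1$ near $0$. We set $\kappa_R=\kappa(\nu/R)$ and
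$$\Psi_R(P)=\mathrm{p.v.}\int_{\mathrm{Sp}_4(\mathbf Z)\backslash\mathfrak H_2}f\,\Theta_P\,\kappa_R\,\frac{dZ}{(\det Y)^3}.$$

**Lemma 5.2.** *There are constants $c_R$ such that $\Psi_R-c_R$ converges as $R\to\infty$, with all derivatives, locally uniformly on $\mathcal G^\circ$. The limit is $O(|\log r|)$ at generic points of the discriminant locus.*

This limit is our definition of $\Psi$. It is $O(\mathbb L)$-invariant and is determined up to an additive constant.

*Proof.* By reduction theory, the quotient is covered, outside a compact set, by two regions:

- (a) $(\tau_1,z)$ lies in a compact set and $y_2$ is large;
- (b) $y_1$ is large, $y_1\le\frac65y_2$ and $|\operatorname{Im}z|\le\frac23y_1$.

We use a partition of unity with bounded derivatives which, like $\kappa_R$, is independent of $\operatorname{Re}\tau_2$ in (a) and of $\operatorname{Re}Z$ in (b).

By the product expansion [12], in both regions $\chi_{10}$ is a unit times $q_2\eta(\tau_1)^{18}\vartheta(\tau_1,z)^2$, where $\vartheta$ is the odd Jacobi theta function. Thus $\vartheta^4f$ is $O(e^{Cy_2})$ and has at most a simple pole in $q_2$. Each of its coefficients in $q_2$ is $O(e^{Cy_1})$. In (b), $q_1q_2\sin^4(\pi z)f$ is a power series in $q_1,q_2$ whose coefficients are Laurent polynomials in $e^{2\pi iz}$.

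Integrate the term of index $(\lambda_1,\lambda_2)$ over all variables except $y_1,y_2$. The result vanishes unless $\lambda_2^2\ge-2$. In (b), it also vanishes unless $\lambda_1^2\ge-2$. We claim that it is
$$O\big(y_1^{-1/2}y_2^{-3/2}\exp(-cy_1|\lambda_{1+}|^2-cy_2|\lambda_{2+}|^2)\big),\tag{5.1}$$
with $|\lambda_1|$ in place of $|\lambda_{1+}|$ in (a).

Indeed, a principal value is bounded by four derivatives in $z$ of the numerator, and $|E_{\lambda_1\lambda_2}|\le\exp(-c\sum y_j|\lambda_j|^2)$. This proves (5.1) when $|\lambda_2|$ is large. Each of the finitely many other $\lambda_2$ selects one coefficient in $q_2$. This proves (5.1) in (a), and also in (b) when $|\lambda_1|$ is large. For the finitely many remaining pairs in (b), integration over $\operatorname{Re}\tau_1$ and $\operatorname{Re}\tau_2$ reduces the meromorphic factor to a rational function of $e^{2\pi iz}$ whose only pole in $\mathbf C^\times$ is $1$. Its principal value integral over $\operatorname{Re}z$ is a step function of $\operatorname{Im}z$ plus a distribution supported at $0$. So (5.1) holds again.

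The term $\lambda_1=\lambda_2=0$ is independent of $P$, and we take it as $c_R$. For $\lambda\neq0$ with $\lambda^2\ge-2$, we have $|\lambda|^2\le2|\lambda_+|^2+2$, and $|\lambda_+|$ is locally bounded below on $\mathcal G^\circ$. So the sum of the other bounds (5.1) is integrable. Derivatives in $P$ only add polynomial factors in the $y_j|\lambda_j|^2$.

Near a generic point of $\mathcal H_\delta$, the only unbounded terms have $\lambda_1,\lambda_2\in\{0,\pm\delta\}$. They are $O\big(\int_1^\infty e^{-cr^2y}\,dy/y\big)$. ∎

### 5.3. Genus two: the Poisson equation

**Proposition 5.3.** *There is a constant $c$, independent of $P$ and $\alpha$, such that*
$$D\Psi=c-32\pi^3\big(8Q_1(\tilde F)-Q_2(\tilde F)\big).$$

*Proof. Step 1.* Let $x$ be the column with entries $x_j=\lambda_j\cdot\alpha$, and let $\Pi=(\lambda_{j+}\cdot\lambda_{k+})$. The function $E_{\lambda_1\lambda_2}$ is $e^{-2\pi\operatorname{tr}Y\Pi}$ times a holomorphic function independent of $P$. By (2.1), $D$ multiplies it by
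$$16\pi^2\,{}^txY\Pi Yx-12\pi\,{}^txYx-4\pi\operatorname{tr}Y\Pi .$$
Regard $M=2Y-8\pi Yx\,{}^txY$ as a vector field on the space of matrices $Y$. Its divergence for the measure $(\det Y)^{-3/2}dY$ is $-12\pi\,{}^txYx$. The other two terms above add up to $-2\pi\operatorname{tr}M\Pi$. Hence
$$\frac{D\Theta_P}{(\det Y)^3}=-2i\sum_{j\le k}\frac{\partial g_{jk}}{\partial\bar Z_{jk}},\qquad g=(\det Y)^{-3/2}\sum_{\lambda_1,\lambda_2}M\,E_{\lambda_1\lambda_2}.$$
By the theta transformation formula, inserting the Hermite polynomial $x\,{}^tx-Y^{-1}/4\pi$ in $\Theta_P$ gives a form of weight $\det^8\otimes\operatorname{Sym}^2$. So $f(\det Y)^3g$ is an invariant vector field of type $(0,1)$, and Stokes' theorem applies on the quotient.

It expresses $D\Psi_R$ as a term containing $\bar\partial\kappa_R$ plus a residue along $z=0$. In the former, the part with $\lambda_1=\lambda_2=0$ is independent of $(P,\alpha)$. The other parts tend to zero by (5.1) and dominated convergence. It remains to find the limit of the residue.

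*Step 2.* Put $t=2\pi iz$ and $s_j=1/4\pi y_j$. The residue is
$$\int_{\mathfrak H\times\mathfrak H}\operatorname{Res}_{t=0}\big(f\,g_{12}\,\kappa_R\,\psi\big)\big|_{\bar z=0}\,d\tau_1d\tau_2 .$$
Here we take Taylor series in $z,\bar z$, and $\psi$ is any function whose translates under the stabilizer of $\{z=0\}$ in $\mathrm{Sp}_4(\mathbf Z)/\pm1$ add up to $1+O(|z|^4)$.

This stabilizer acts on $\mathfrak H\times\mathfrak H$ through $\mathrm{PSL}_2(\mathbf Z)^2\rtimes\mathfrak S_2$, with kernel $z\mapsto\pm z$. The map
$$Z\mapsto(\tau_1',\tau_2')=\big(\tau_1-z^2/2iy_2,\ \tau_2-z^2/2iy_1\big)$$
is equivariant up to $O(|z|^4)$. So we take $\psi=\frac14\psi_1(\tau_1')\psi_1(\tau_2')$, where the $\mathrm{PSL}_2(\mathbf Z)$-translates of $\psi_1$ add up to $1$. With $\mathsf d_j=(2\pi i)^{-1}\partial_{\tau_j}$, we have
$$4\psi\equiv\big(1+t^2(s_2\mathsf d_1+s_1\mathsf d_2)\big)\psi_1(\tau_1)\psi_1(\tau_2)\pmod{\bar z,\,z^4}.\tag{5.2}$$

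Let a prime on $\eta$ or $E_2$ denote evaluation at $\tau_2$ instead of $\tau_1$. The Taylor expansions of Igusa's forms begin with
$$\chi_{10}=(\eta\eta')^{24}\big(t^2+\tfrac1{12}E_2E_2't^4+\cdots\big),\qquad\chi_{12}=(\eta\eta')^{24}\big(12+E_2E_2't^2+\cdots\big).$$
Indeed, in each case the first coefficient is a cusp form of weight $(12,12)$. The next one is a multiple of $\mathsf d_1\mathsf d_2$ of the first, as there is no cusp form of weight $14$. The constants are read off from the coefficient of $q_1q_2$. Thus
$$f=(\eta\eta')^{-24}\big(12t^{-4}-E_2E_2't^{-2}+O(1)\big).\tag{5.3}$$

*Step 3.* Put $\sigma=s_1s_2$ and $l=\lambda_{1-}\cdot\lambda_{2-}$. Setting $\bar z=0$ means $\operatorname{Im}z=-t/4\pi$. Therefore
$$g_{12}=-8\pi(y_1y_2)^{-1/2}\sum p(t)\,E_{\lambda_1}(\tau_1)E_{\lambda_2}(\tau_2),$$
$$p(t)=\sum_np_nt^n=(1-\sigma t^2)^{-3/2}a(t)e^{lt},\qquad a(t)=(x_1-s_1x_2t)(x_2-s_2x_1t)+\sigma t .$$
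Consider the tensors $\mathbf h=(h_{1c})$, $\mathbf k=(\sum_dh_{1cdd})$ and $\mathbf m=(h_{1bcd})$ evaluated at $(\lambda_1,s_1)$. Let $\mathbf h',\mathbf k',\mathbf m'$ be their values at $(\lambda_2,s_2)$. We claim that
$$p_1=\mathbf h\cdot\mathbf h',\qquad p_3=\tfrac16\mathbf m\cdot\mathbf m'+12\sigma p_1+\tfrac12\big(s_2\mathbf k\cdot\mathbf h'+s_1\mathbf h\cdot\mathbf k'\big).\tag{5.4}$$

Put $n=s_2|\lambda_{1-}|^2+s_1|\lambda_{2-}|^2$. Applying $\prod_j(x_j-s_j\partial_{x_j})$ to Mehler's formula in dimension $19$ gives
$$\sum_k\frac{t^k}{k!}\sum_{c_1,\dots,c_k}h_{1c_1\cdots c_k}h'_{1c_1\cdots c_k}=\frac{a(t)-\sigma^2t^3}{(1-\sigma t^2)^{23/2}}\exp\frac{lt-nt^2/2}{1-\sigma t^2}.$$
The coefficient of $t$ gives $p_1=\mathbf h\cdot\mathbf h'$. The coefficient of $t^3$ gives
$$\tfrac16\mathbf m\cdot\mathbf m'=p_3+(10\sigma-n/2)p_1+\sigma(x_1x_2l-\sigma).$$
On the other hand, $\mathbf k_c=(|\lambda_{1-}|^2-23s_1)\mathbf h_c-2s_1^2\delta_{1c}$, so
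$$s_2\mathbf k\cdot\mathbf h'+s_1\mathbf h\cdot\mathbf k'=(n-44\sigma)p_1-2\sigma(x_1x_2l-\sigma).$$
These two identities prove (5.4). With $\hat E_2=E_2-12s$, the expression for $\mathbf k$ also gives
$$\mathsf d\big(y^{-1/2}\eta^{-24}\mathbf hE_\lambda\big)=y^{-1/2}\eta^{-24}\big(\tfrac12\mathbf k-\hat E_2\mathbf h\big)E_\lambda.\tag{5.5}$$

*Step 4.* We first omit $\kappa_R$. Insert (5.2) and (5.3), and move the derivatives off $\psi_1$ by means of (5.5). The residue becomes the integral over $(\mathrm{SL}_2(\mathbf Z)\backslash\mathfrak H)^2$ of
$$-2\pi(y_1y_2)^{-1/2}(\eta\eta')^{-24}\sum b\,E_{\lambda_1}E_{\lambda_2},$$
where
$$b=12p_3-E_2E_2'p_1-12s_2\big(\tfrac12\mathbf k-\hat E_2\mathbf h\big)\cdot\mathbf h'-12s_1\mathbf h\cdot\big(\tfrac12\mathbf k'-\hat E_2'\mathbf h'\big).$$
By (5.4),
$$b=2\,\mathbf m\cdot\mathbf m'-\hat E_2\hat E_2'\,\mathbf h\cdot\mathbf h' .$$

To restore the cutoff, write $\kappa_R\equiv\kappa^{(0)}(\tau_1',\tau_2')+t^2\kappa^{(2)}(\tau_1',\tau_2')$ modulo $\bar z,z^4$. This replaces $b$ by $\kappa^{(0)}b+12\kappa^{(2)}p_1$. On the fundamental domain, the two coefficients are uniformly bounded and are independent of $\operatorname{Re}\tau_j$ for $y_j\ge2$. They tend to $1$ and $0$. Every genus one integrand involved is $O(y^{-3/2})$ after integration over $\operatorname{Re}\tau$. So the cutoff disappears in the limit.

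Finally, $\Theta_{1c}/\eta^{24}$ has weight $-2$, so the sum of (5.5) over $\lambda$ has integral zero by Stokes' theorem. We may therefore replace $\hat E_2\mathbf h$ by $\frac12\mathbf k$, and likewise at $\tau_2$. The limit of the residue is
$$-2\pi(8\pi)^2\big(2Q_1(\tilde F)-\tfrac14Q_2(\tilde F)\big).\qquad∎$$

## 6. Behavior near the discriminant locus

**Proposition 6.1.** *As $P$ tends to a generic point of $\mathcal H_\delta$, we have*
$$\zeta'(0),\ \mathcal E=O(\log^2r),\qquad F_{1111}=\frac{(\delta\cdot\alpha)^4}{4\sqrt2\,\pi r}+o(1/r).$$

*Proof. Step 1.* It suffices to argue along subsequences. The diameters are bounded ([1], [20, Lemma 6.9]), so the metrics are non-collapsed. By [17], the first eigenvalue is bounded below, the heat kernels satisfy uniform Gaussian upper bounds, and $|G(x,y)|\le Cd(x,y)^{-2}$.

For a suitable complex structure, $\delta$ is the class of a curve of area $\sqrt2r\to0$. So the curvature is unbounded. Let $\epsilon^{-2}=\max|W|$, attained at $x_0$.

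Every smooth non-flat blow-up limit is a hyperkähler ALE space [2], and its second homology is an ADE root lattice [16]. Each of its roots gives a root of $\mathbb L$ whose projection to $P$ tends to zero, and such a root must be $\pm\delta$. Thus every such limit is an Eguchi–Hanson space, and $r\asymp\epsilon^2$.

Put $\varrho=\epsilon+d(\cdot,x_0)$. Then $|W|\le C\varrho^{-2}$. Otherwise, point selection would produce a second such limit in a region disjoint from the first, contradicting $\delta^2\ne0$. So the ball $B(x,c\varrho(x))$ has bounded geometry at scale $\varrho(x)$.

*Step 2.* By elliptic estimates, $e$ and all $\varphi_{ab}$ are $O(\varrho^{-4})$. They are also bounded in $L^1$. Splitting the Green integral at distance $c\varrho$ shows that $w$ and $u_{ab}$ are $O(\varrho^{-2})$. Since $\int\varrho^{-4}=O(|\log r|)$, both $\|w\|^2$ and $T$ are $O(|\log r|)$.

For $t\le1$, the heat kernel satisfies
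$$\big|k_t(x,x)-(4\pi t)^{-2}-e(x)/90\big|\le C\varrho^{-4}\min(1,t/\varrho^2).$$
For $t\ge\varrho^2$, this follows from the Gaussian bound. For $t\le\varrho^2$, it is the local heat expansion on $B(x,c\varrho)$, whose boundary error is controlled by the Gaussian bound. Taking Mellin transforms gives $\zeta'(0)=O(\log^2r)$ and $\zeta^*(2)=O(|\log r|)$.

*Step 3.* The region $\varrho\ge R\epsilon$ contributes $O(R^{-2})$ to $r(\varphi,u)$. On its complement, after rescaling, $\alpha$ converges to an $L^2$ harmonic form on the Eguchi–Hanson space. Likewise $u$ converges to the decaying solution of $\Delta u=\varphi$. So the limit of the scale invariant quantity $r(\varphi,u)$ can be computed on that space.

Use the standard radial coordinate $x\ge1$. The volume element is $\pi^2x^3dx$, and the radial Laplacian is $-x^{-3}\partial_x(x^3-x^{-1})\partial_x$. The exceptional sphere has area $\pi$, so $r=\pi/\sqrt2$. The $L^2$ harmonic forms make up a line. Its unit generator has
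$$(\delta\cdot\alpha)^2=2,\qquad\varphi=\frac4{\pi^2x^8},\qquad u=\frac1{2\pi^2x^2}.$$
Thus $3r(\varphi,u)=1/\sqrt2\pi$. The general case follows by homogeneity in $\alpha$. ∎

## 7. Proof of Theorem 1.1

### 7.1. Comparison of the two sides

**Lemma 7.1.** *We have $F=\tilde F$.*

*Proof.* By Proposition 3.2, Lemma 5.1 and Proposition 6.1, the function $F_{1111}-\tilde F_{1111}$ of $(P,\alpha)$ satisfies the hypotheses of Lemma 2.1 (1) with $k=15$. So it vanishes. A symmetric tensor is determined by its quartic form. ∎

Now set
$$h=105\,\zeta'(0)+\pi^2\mathcal E-\Psi/16\pi .$$
By (4.2), Proposition 5.3 and Lemma 7.1, $Dh=154-c/16\pi$ is a constant. By Lemma 5.2 and Proposition 6.1, $h=O(\log^2r)$ at generic points of the discriminant locus. Lemma 2.1 (2) shows that $h$ is constant. This proves Theorem 1.1. ∎

### 7.2. Enriques surfaces

Let $S=X/\iota$, and let $\Delta_\pm$ be the Laplacian on the functions with $\iota^*f=\pm f$. Then $\Delta_S=\Delta_+$ and $\det\Delta=\det\Delta_+\det\Delta_-$. By Yoshikawa's theorem ([23]; see [24, Sect. 4] for this formulation), $\det\Delta_+/\det\Delta_-$ is a constant multiple of $\|\Phi(S)\|^{1/4}$. Hence
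$$\log\det\Delta_S=-\tfrac12\zeta'(0)+\tfrac18\log\|\Phi(S)\|+\text{const},$$
and Corollary 1.2 follows from Theorem 1.1. ∎

### 7.3. Open problems

*Problem 1.* Fix a normalization of $\Psi$ and determine $C$. The degeneration to a flat Kummer orbifold should reduce this to a relative determinant on the Eguchi–Hanson space.

*Problem 2.* The results of [7] suggest that $T$ is itself a theta lift of a derivative of $1/\chi_{10}$. If so, $T$ could be moved to the automorphic side of Theorem 1.1.

*Problem 3.* On Kummer surfaces of product type, $\Phi$ produces $j(\tau)-j(\tau')$ [13]. Does $\Psi$ have a comparable description there?

## References

1. M. Anderson, *The $L^2$ structure of moduli spaces of Einstein metrics on 4-manifolds*, Geom. Funct. Anal. 2 (1992).
2. S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).
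3. A. Besse, *Einstein Manifolds*, Springer, 1987.
4. R. Bittleston, A. Sharma, D. Skinner, *Quantizing the non-linear graviton*, Comm. Math. Phys. 403 (2023).
5. R. Borcherds, *The moduli space of Enriques surfaces and the fake monster Lie superalgebra*, Topology 35 (1996).
6. R. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).
7. G. Bossard, C. Cosnier-Horeau, B. Pioline, *Exact effective interactions and 1/4-BPS dyons in heterotic CHL orbifolds*, SciPost Phys. 7 (2019).
8. L. Brown, R. Carlitz, D. Creamer, C. Lee, *Propagation functions in pseudoparticle fields*, Phys. Rev. D 17 (1978).
9. K. Costello, *Quantizing local holomorphic field theories on twistor space*, arXiv:2111.08879.
10. S. Donaldson, *Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles*, Proc. London Math. Soc. 50 (1985).
11. A. Gerasimov, A. Kotov, *Transgression on hyperkähler manifolds and generalized higher torsion forms*, arXiv:math/0012248.
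12. V. Gritsenko, V. Nikulin, *Siegel automorphic form corrections of some Lorentzian Kac–Moody Lie algebras*, Amer. J. Math. 119 (1997).
13. S. Kawaguchi, S. Mukai, K.-I. Yoshikawa, *$j$-invariant and Borcherds $\Phi$-function*, arXiv:2103.02540.
14. E. Kiritsis, N. Obers, B. Pioline, *Heterotic/type II triality and instantons on K3*, arXiv:hep-th/0001083.
15. K. Köhler, G. Weingart, *Quaternionic analytic torsion*, arXiv:math/0105103.
16. P. Kronheimer, *A Torelli-type theorem for gravitational instantons*, J. Differential Geom. 29 (1989).
17. P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
18. S. Ma, K.-I. Yoshikawa, *K3 surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space IV*, Compositio Math. 156 (2020).
19. N. Obers, B. Pioline, *Eisenstein series and string thresholds*, Comm. Math. Phys. 209 (2000).
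20. Y. Odaka, Y. Oshima, *Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan–Shalen type*, arXiv:1810.07685.
21. B. Pioline, *A theta lift representation for the Kawazumi–Zhang and Faltings invariants of genus-two Riemann surfaces*, arXiv:1504.04182.
22. A. Todorov, *Determinants of the Calabi–Yau metrics on K3 surfaces, discriminants, theta lifts and counting problems in the A and B models*, arXiv:math/0612161.
23. K.-I. Yoshikawa, *K3 surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space*, Invent. Math. 156 (2004).
24. K.-I. Yoshikawa, *Real K3 surfaces without real points, equivariant determinant of the Laplacian, and the Borcherds $\Phi$-function*, arXiv:math/0601428.
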